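\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\sfl}{\mathrm{sf}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Almost toric K3 surfaces are K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the symplectic form of every almost toric K3 surface is K\"ahler for some complex structure. We deduce that a K\"ahler K3 surface has an almost toric fibration over a given nodal integral affine sphere if and only if their periods match. We verify this condition for the intersection complex of a type III Kulikov model with almost toric components, without a symplectic form on the total space, and for the intersection complex of a toric degeneration. This extends a theorem of Chakravarthy and Groman. In particular, a smooth anticanonical hypersurface in a Gorenstein toric Fano threefold, singular or not, fibres over the Gross--Siebert sphere.
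\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}
A \emph{symplectic K3 surface} is a symplectic manifold $(V,\om)$ diffeomorphic to a complex K3 surface. The form $\om$ is \emph{of K\"ahler type} if it is K\"ahler for some complex structure on $V$. On a K3 surface it is enough that $\om$ tame a complex structure \cite[\S1.4]{LN}.

Chakravarthy and Groman \cite{CG} showed that the smooth fibre of a suitable type III degeneration has an almost toric fibration (ATF) over the intersection complex. In this paper we determine, for every symplectic K3 surface, all the integral affine spheres over which it has an ATF.

\begin{defn}\label{df:sphere}
The \emph{nodal plane} $\bB$ is $\R^2$ with the integral affine structure on $\R^2\setminus 0$ given by the two \emph{standard charts}
\begin{align*}
(x_1,x_2)&\quad\text{off the ray }\{x_1=0,\ x_2\le 0\},\\
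(x_1,\,x_2-\max(0,x_1))&\quad\text{off the ray }\{x_1=0,\ x_2\ge 0\}.
\end{align*}
A \emph{nodal sphere} is a $2$-sphere $B$ with a finite set of \emph{nodes} and an integral affine structure on their complement $B_0$, such that each node has a neighbourhood isomorphic to a neighbourhood of $0\in\bB$. Transition maps lie in $GL_2(\Z)\ltimes\R^2$.
\end{defn}

Our ATFs have one focus-focus point on each nodal fibre, which can always be arranged by nodal slides \cite{Sy}. An ATF \emph{over $B$} is one whose flux coordinates induce the given affine structure. The base of an ATF on a symplectic K3 surface is a nodal sphere. Conversely, every nodal sphere $B$ is the base of an ATF $(X,\om_X)\to B$, and $X$ is then a symplectic K3 surface \cite{Zu,LS}.

Let $f_B\in H^2(X;\Z)$ be Poincar\'e dual to a fibre. Put $L_B=f_B^\perp/\Z f_B$, and let $\rho_B\in L_B\otimes\R$ be the image of $[\om_X]$. We call $(L_B,\rho_B)$ the \emph{period} of $B$. It depends only on $B$ (Proposition \ref{prop:twist}); in affine terms $\rho_B$ is the radiance obstruction, see \cite{KS}. The lattice $L_B$ is even and unimodular of signature $(2,18)$, and $\rho_B^2=2\Area(B)$.

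\begin{thm}\label{thm:kahler}
If a symplectic K3 surface admits an almost toric fibration, then its symplectic form is of K\"ahler type.
\end{thm}

\begin{thm}\label{thm:criterion}
Let $(V,\om)$ be a symplectic K3 surface, let $B$ be a nodal sphere, and let $f\in H^2(V;\Z)$. Then $(V,\om)$ has an ATF over $B$ with fibre class $\pm f$ if and only if the following hold:
\begin{enumerate}
\item $\om$ is of K\"ahler type;
\item $f$ is primitive and $f^2=f\cdot[\om]=0$;
\item some isometry $L_B\to f^\perp/\Z f$ takes $\rho_B$ to the image of $[\om]$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Two almost toric K3 surfaces are symplectomorphic, up to the sign of the form, if and only if an isometry of their cohomology lattices matches the symplectic classes.
\item Let $\om$ be a K\"ahler form on a K3 surface $V$ whose class is integral and primitive. Then $(V,\om)$ has an ATF over $B$ if and only if $\rho_B\in L_B$ and $2\Area(B)=[\om]^2$.
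\item A symplectic K3 surface $(V,\om)$ is almost toric if and only if $\om$ is of K\"ahler type and $[\om]$ is orthogonal to a nonzero integral class of square zero.
\end{enumerate}
\end{cor}

The ``if'' half of (3) is the classical construction by hyperk\"ahler rotation, as in \cite{GW}. The converse is the new part.

\subsection{Degenerations and toric hypersurfaces}
Theorem \ref{thm:criterion} makes the existence of a fibration over an intersection complex a topological question. We settle it for the following class of families.

\begin{defn}\label{df:deg}
An \emph{admissible degeneration} is a proper flat holomorphic map $\pi:\cX\to D$ from a complex space to a disc, whose fibres $\cX_t$, $t\neq0$, are smooth K3 surfaces, and which has the following properties.
\begin{itemize}
\item $\cX_0$ is reduced. Outside a finite set of \emph{vertices} it is smooth or has two branches crossing normally.
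\item Near a vertex $p$, the space $\cX$ is isomorphic to a neighbourhood of the fixed point in an affine toric threefold, with character lattice $M_p$. Here $\pi$ is a unit times a character $m_p\in M_p$ vanishing to order one on each toric divisor.
\item On each component $X_i$ of the normalization of $\cX_0$, the preimage $D_i$ of the singular locus is a cycle of rational curves, whose nodes are the points over the vertices. The \emph{intersection complex} $\Delta_\cX$, which has a $2$-cell for each $X_i$, an edge for each double curve and a $0$-cell for each vertex, is a sphere.
\end{itemize}
An \emph{almost toric datum} on $\cX$ consists of a class $a\in H^2(\cX;\R)$ and, for each $i$, a symplectic form $\om_i$ on $X_i$ in the class $a|_{X_i}$ together with an ATF $\mu_i:(X_i,\om_i)\to B_i$ over a disc, with $\mu_i^{-1}(\partial B_i)=D_i$. We require $\om_i$ to induce the complex orientations of $X_i$ and $D_i$. If $X_i$ is singular at a node of $D_i$, then near that point $\om_i$ is an orbifold form and $\mu_i$ is a toric moment map.
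\end{defn}

Kulikov models of type III are admissible. So are toric degenerations of K3 surfaces, in the sense of Gross and Siebert \cite{GS}, with smooth general fibre. On a toric degeneration, any class $a$ that is ample on every $X_i$ gives a datum, with the moment maps as the $\mu_i$.

\begin{lemma}\label{lm:affine}
An almost toric datum determines integers $n_e\ge0$, one for each edge $e$. Together with any choice of $n_e$ distinct interior points on each edge, it makes $\Delta_\cX$ a nodal sphere whose $2$-cells are the $B_i$ and whose remaining nodes are the chosen points. For a Kulikov model all $n_e$ vanish, and this is the structure of \cite{CG}. For a toric degeneration with its moment maps, it is the Gross--Siebert structure with the singular point on $e$ split into $n_e$ nodes.
\end{lemma}

The construction is given in \S\ref{ss:affine}.

\begin{thm}\label{thm:deg}
Let $\cX$ be an admissible degeneration with an almost toric datum, and let $t\ne0$. For every form $\om$ of K\"ahler type in the class $a|_{\cX_t}$, the manifold $(\cX_t,\om)$ has an ATF over the nodal sphere $\Delta_\cX$.
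\end{thm}

\begin{rmk}
The main theorem of \cite{CG} is the special case in which $\cX$ is a Kulikov model and all the forms are restrictions of one symplectic form on $\cX$. That form is assumed there to tame the complex structure, to be compatible with it near the triple points, and to make the double curves orthogonal at those points. In Theorem \ref{thm:deg} the total space may be singular and carries only a cohomology class. The case of toric degenerations solves \cite[Problem 2]{CG} for K3 surfaces.
\end{rmk}

\begin{cor}\label{cor:toric}
Let $Z$ be a projective Gorenstein toric threefold with $-K_Z$ nef, and let $a\in H^2(Z;\R)$ be an ample class with moment polytope $P$. Let $V\in|-K_Z|$ be smooth and let $\om$ be a K\"ahler form on $V$ in the class $a|_V$. Then $(V,\om)$ has an ATF over $\partial P$ with its Gross--Siebert structure, the singular point on each edge being split into nodes.
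\end{cor}

For smooth Fano $Z$ this is proved in \cite{CG}, where the singular Fano case is stated as an expectation.

\subsection{Context and earlier work}
It is conjectured that every symplectic form on a K3 surface is of K\"ahler type; see \cite{Do,Sa}. Almost toric K3 surfaces are natural test cases, since they are built from affine data by cutting and pasting \cite{Zu,LS,CBM}. Leung and Symington \cite{LS} identified them up to diffeomorphism.

To our knowledge, Theorem \ref{thm:kahler} was previously known for special families of bases: those coming from elliptic K3 surfaces, the intersection complexes of \cite{CG}, and the spheres of Hacking and Keating \cite{HK}. The last are constructed from type III surfaces, so as to realize every integral K\"ahler class. Both \cite{CG} and \cite{HK} compare an almost toric manifold with the smooth fibre of a Kulikov model. This cannot reach a general base. Indeed, a class coming from a type III model is fixed by the monodromy, so its image in $f^\perp/\Z f$ is orthogonal to a nonzero lattice vector. A recent preprint \cite{OAI} announces that hypersymplectic triples deform to hyperk\"ahler ones. It takes three closed forms as input, and we do not use it.

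Our construction draws on ideas from mirror symmetry. Correcting the semi-flat complex structure over a nodal sphere was proposed by Fukaya \cite{Fu}. Kontsevich and Soibelman \cite{KS} carried this out over a non-archimedean field, with the local model $uv=1+w$. The torus fibration on that model goes back to Gross \cite{Gr} and Auroux \cite{Au}. Gluing to a semi-flat structure with exponentially small error is the method of Gross and Wilson \cite{GW}, who start from a given elliptic K3 surface. It is also known that the complex and the symplectic manifolds attached to a lattice sphere are diffeomorphic; see \cite[\S8]{AET}. Our perturbation argument is a variant, for pairs of forms, of Donaldson's framework \cite{Do}, which was used for triples in \cite{Fo}. What we add is that the correction can be made over any nodal sphere, and in such a way that the imaginary part of the holomorphic form is exactly the almost toric form.

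\subsection{Outline of the proof}
Let $(X,\om)\to B$ be an ATF. Instead of looking for a complex structure compatible with $\om$, we look for one in which $\om$ is the imaginary part of a holomorphic $2$-form. The theorems of Siu and Yau then provide a hyperk\"ahler metric, and $\om$ is one of its K\"ahler forms. There are two steps.
\begin{itemize}
\item The \emph{preparatory step} (\S\ref{sec:prep}). In action-angle coordinates, $\om$ is the imaginary part of $d(x_1+i\theta_1)\wedge d(x_2+i\theta_2)$. Near a nodal fibre it is the imaginary part of the volume form of $\{uv=1+w\}$. After $B$ is dilated by a large factor, these two forms can be joined to a closed form whose square is exponentially small.
\item The \emph{analytic step} (\S\ref{sec:analytic}). We add a real closed form to make the square vanish. The linearized equation has a right inverse whose norm depends only on the local geometry, so the growing diameter does no harm.
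\end{itemize}
Theorem \ref{thm:criterion} then follows from the Torelli theorem. To prove Theorem \ref{thm:deg} we embed, topologically, a large part of an ATF over $\Delta_\cX$ in $\cX_t$ and compare periods (\S\ref{sec:deg}).

\subsection{Limitations}
Unlike the fibration of \cite{CG}, the one in Theorem \ref{thm:deg} is not obtained from the $\mu_i$ by parallel transport. We make no claim that its fibres are special Lagrangian. We use no small resolutions, so \cite[Question 1]{CG}, which asks whether suitable ones exist, is not answered here. The use of holomorphic symplectic forms has no evident analogue for Calabi--Yau threefolds.

\section{The preparatory step}\label{sec:prep}

In this section we describe all ATFs over a nodal sphere and put approximately holomorphic $2$-forms on them. Here and in \S\ref{ss:proofkahler} we divide fluxes by $2\pi$, so that angles have period $2\pi$. This only rescales the symplectic form.

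\subsection{Semi-flat forms}\label{ss:sf}
Let $B$ be a nodal sphere or the nodal plane. Orient $B$, and choose an oriented affine atlas of $B_0$ that consists, near each node, of the two standard charts. This is possible because $\bB$ has the orientation-reversing automorphism $(x_1,x_2)\mapsto(x_1,\max(0,x_1)-x_2)$.

Fix $c\in\R$. Multiply each chart by $(\R/2\pi\Z)^2$, and glue over a transition map $x'=Ax+b$, $A\in SL_2(\Z)$, by
\[
\theta'=A\theta+cb .
\]
This defines a torus bundle $X_c^{\sfl}\to B_0$. The coordinates $\zeta=x+i\theta$ change by $\zeta'=A\zeta+(1+ic)b$, so the forms
\[
\Om_{\sfl}=d\zeta_1\wedge d\zeta_2,\qquad \Im\Om_{\sfl}=dx_1\wedge d\theta_2+d\theta_1\wedge dx_2
\]
are globally defined. The bundle is a Lagrangian fibration for $\Im\Om_{\sfl}$ and induces the given affine structure. A Riemannian metric $h=\sum h_{kl}\,dx_kdx_l$ on $B_0$ gives a Hermitian metric
\[
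g_{\sfl}=\sum h_{kl}\,(dx_kdx_l+d\theta_kd\theta_l).
\]
Near a node all transition maps are linear, so there the construction does not depend on $c$.

On $\bB\setminus0$ we fix a metric $h$ whose coefficients in the standard charts are homogeneous of degree $0$. Let $\cE=\sum x_k\partial_{x_k}$ be the Euler field and let $|x|$ be its length. A tensor over $\{|x|\ge1\}$ \emph{decays} if, for some $\delta>0$, it and each of its covariant derivatives are $O(e^{-\delta|x|})$ with respect to $g_{\sfl}$.

\subsection{The local model at a node}
Consider
\[
W=\{(u,v,w)\in\C^2\times\C^*: uv=1+w\},\qquad
\Om_W=\frac{dw}{w}\wedge\frac{du}{u}=-\frac{du\wedge dv}{w}.
\]
Put $\om_W=\Im\Om_W$, $x_1=\log|w|$ and $m=|u|^2-|v|^2$.

\begin{lemma}\label{lm:model}
The map $(x_1,m):(W,\om_W)\to\R^2$ is an ATF over $\bB$, and the locus $u,v,w>0$ is a Lagrangian section.
\end{lemma}

\begin{proof}
The map is proper and surjective, with connected fibres. Up to sign, $x_1$ generates the circle action $(e^{i\vartheta}u,e^{-i\vartheta}v,w)$, which preserves $m$. So $x_1$ and $m$ commute. Where $(u,v)\neq0$ we have $dx_1\ne0$, and $m$ has positive derivative along the flow $(e^ru,e^{-r}v,w)$, which preserves $x_1$. Hence $u=v=0$ is the only critical point.

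At that point, in the coordinates $P=u+i\bar v$ and $Q=\bar u+iv$, we have $\om_W=-\frac12\Re(dP\wedge dQ)$, and the quadratic part of $m-2ix_1$ is $PQ$. So the point is nondegenerate of focus-focus type, and it has the standard normal form \cite{VW}. The positive real locus is a section, and $\Om_W$ is real on it.

Write $\phi=\arg w$ and $\psi=\arg u$. Off the ray $\{x_1=0,\ m\le0\}$ we have $u\neq0$ and
\begin{equation}\label{eq:omW}
\om_W=dx_1\wedge d\psi+d\phi\wedge d\log|u| .
\end{equation}
Let $\langle\cdot\rangle$ denote the mean over $\phi$ at fixed $(x_1,m)$. By \eqref{eq:omW}, the functions $x_1$ and $x_2=\langle\log|u|\rangle$ are action coordinates there. Off the opposite ray we may replace $u$ by $1/v$. The second action coordinate becomes $-\langle\log|v|\rangle$, which equals $x_2-\max(0,x_1)$ by Jensen's formula. The function $x_2$ is continuous on $\R^2$, and for fixed $x_1$ it increases from $-\infty$ to $\infty$ with $m$. For $m=0$ it equals $\frac12\max(0,x_1)$. Thus $(x_1,x_2)$ identifies the base with $\bB$.
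\end{proof}

Action-angle coordinates based on this section identify $(W,\om_W)$, away from the nodal fibre, with the semi-flat bundle over $\bB\setminus0$.

\begin{lemma}\label{lm:decay}
Over $\bB\setminus 0$ we have $\Om_W-\Om_{\sfl}=d\alpha$ for a real $1$-form $\alpha$ that decays. There is a Hermitian metric $g_W$ on $W$ such that $g_W-g_{\sfl}$ decays.
\end{lemma}

\begin{proof}
We first show that $\Om_W-\Om_{\sfl}$ decays. By the symmetry $u\leftrightarrow v$ we may work over $\{m\ge0\}$. This is a closed sector in the first standard chart, so decay can be tested with coordinate derivatives.

Define $s>0$ by $m=e^{2s}-(1+e^{2x_1})e^{-2s}$, and put
\[
N=1+e^{2x_1}+e^{4s},\qquad \kappa=\frac{e^{4s}}N,\qquad \varepsilon=\frac{2e^{x_1}\cos\phi}{N}.
\]
Solving $|u|^2-|1+w|^2|u|^{-2}=m$ gives
\begin{equation}\label{eq:u}
|u|^2=e^{2s}\left(1+\frac{2\varepsilon}{1+\sqrt{1+4\kappa\varepsilon}}\right).
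\end{equation}
In the variables $(x_1,s,\phi)$, the function $\kappa$ and each of its derivatives are bounded. The function $\varepsilon$ and each of its derivatives are bounded by a multiple of
\[
e^{x_1}/N\le e^{-\max(|x_1|,2s)}.
\]
By \eqref{eq:u}, $\log|u|-s$ and all its derivatives are exponentially small as $|x_1|+s\to\infty$. The same holds for its mean $x_2-s$. We may therefore replace the variable $s$ by $x_2$, and conclude that
\[
S(x_1,x_2,\phi)=\int_0^\phi(\log|u|-x_2)\,d\phi
\]
and all its derivatives are exponentially small. The function $S$ is periodic in $\phi$.

Substitute $\log|u|=x_2+S_\phi$ in \eqref{eq:omW} and use $d(dS)=0$. This gives
\[
\om_W=dx_1\wedge d(\psi-S_{x_1})+d(\phi+S_{x_2})\wedge dx_2 .
\]
Both expressions in parentheses vanish on the section $\phi=\psi=0$. So the angle coordinates are $\theta_1=\phi+S_{x_2}$ and $\theta_2=\psi-S_{x_1}$. It follows that $\log w-\zeta_1$ and $\log u-\zeta_2$ decay, and hence so does $\gamma=\Om_W-\Om_{\sfl}$.

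The form $\gamma$ is closed. It is real, since the two imaginary parts agree. With $\lambda_r(x,\theta)=(rx,\theta)$, Cartan's formula shows that
\[
\alpha=-\int_1^\infty \lambda_r^*(\iota_\cE\gamma)\,\frac{dr}{r}
\]
is a primitive of $\gamma$, and it decays.

Finally, a complex structure is determined pointwise by its holomorphic $2$-form. So the complex structure $J$ of $W$ differs from the semi-flat one by a decaying tensor. Take a metric $g$ on $W$ equal to $g_{\sfl}$ outside a compact set, and put $g_W=\frac12(g+g(J\cdot,J\cdot))$.
\end{proof}

\subsection{The fibrations over a given base}
Let $B$ be a nodal sphere. We complete $X_c^{\sfl}$ by gluing in, at each node, a neighbourhood of the nodal fibre of $W$. The result is an ATF $\mu_c:(X_c,\om_c)\to B$. The fibration $\mu_0$ has the section $\theta=0$, so its fibre class $f_B$ is primitive.

We will use two known facts.
\begin{itemize}
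\item Two Lagrangian torus bundles over the same integral affine surface are symplectomorphic over the identity, provided the surface has the homotopy type of a graph \cite{Du}.
\item Given two ATFs over $B$, each node has a small disc neighbourhood over which they are symplectomorphic, by a map that covers the identity near the boundary of the disc. This is due to Symington \cite{Sy}; see \cite[Theorem 6.17 and the proof of Theorem 8.5]{Ev}.
\end{itemize}
Part (1) of the next statement is a form of Zung's classification \cite{Zu}.

\begin{prop}\label{prop:twist}
For a $2$-form $\tau$ with compact support in $B_0$, the map $\mu_0$ is an ATF over $B$ for the form $\om_0+\mu_0^*\tau$, whose class is $[\om_0]+(\int\tau)f_B$. Moreover:
\begin{enumerate}
\item every ATF over $B$ is symplectomorphic to some $(X_0,\om_0+\mu_0^*\tau)$, by a map preserving the fibre class;
\item each $(X_0,\om_0+\mu_0^*\tau)$ is symplectomorphic to some $(X_c,\om_c)$.
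\end{enumerate}
In particular the period $(L_B,\rho_B)$ depends only on $B$.
\end{prop}

\begin{proof}
Adding $\mu_0^*\tau$ changes neither the square of $\om_0$, nor its restriction to the fibres, nor the fluxes. This gives the first sentence.

(1) Let $(X,\om)\to B$ be an ATF. Choose a fibred symplectomorphism $\Phi$ from $X_0$ to $X$ over $B_0$, and symplectomorphisms $\Phi_n$ over discs around the nodes $n$, as in the two facts above. Let $\Lambda^*\subset T^*B_0$ be the period lattice, whose stalk is the first homology of the fibre. Over a boundary collar of each disc, $\Phi^{-1}\Phi_n$ is translation by a Lagrangian section $s_n$ of $T^*B_0/\Lambda^*$.

We wish to extend the $s_n$ to a smooth section $s$ over the complement $B'$ of the discs. The only obstruction lies in
\[
H^2(B',\partial B';\Lambda^*)\cong H_0(B';\Lambda^*).
\]
This group is the first homology of a fibre modulo the vanishing cycles. Since $\mu_0$ has a section, it equals $H_1(X_0;\Z)$, which is zero. So $s$ exists. Translation by $s$, followed by $\Phi$, glues with the $\Phi_n$ to a diffeomorphism $X_0\to X$. It pulls $\om$ back to $\om_0+\mu_0^*\tau$, where $\tau=\pm ds$ vanishes on the discs.

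(2) By Moser's theorem, the symplectomorphism type of $\om_0+\mu_0^*\tau$ depends only on $\int\tau$. Let $\chi$ be a function on $B$ that equals $1$ near the nodes and is supported in their standard neighbourhoods. In each chart put $y=x-\chi\cE$. Then $y$ vanishes near the nodes and transforms by $y'=Ay+b$. Hence $(x,\theta)\mapsto(x,\theta+cy)$ defines a diffeomorphism $X_0\to X_c$. It pulls $\om_c$ back to $\om_0+\mu_0^*\tau_c$, where
\[
\tau_c=c\,\dv(y)\,dx_1\wedge dx_2=c\,(2-\dv(\chi\cE))\,dx_1\wedge dx_2 .
\]
By Stokes' theorem $\int\tau_c=2c\Area(B)$, and this takes every real value.
\end{proof}

\subsection{The approximately holomorphic form}
Let $(X,g)$ be a closed oriented Riemannian $4$-manifold with a closed complex $2$-form $\Om$. We write $\Om^\pm$ for the self-dual and anti-self-dual parts, and $H^k$ for the Sobolev space with $k$ derivatives in $L^2$.

\begin{defn}
The triple $(X,g,\Om)$ is \emph{$K$-bounded} if the injectivity radius is at least $1/K$, the curvature and $\Om$ are bounded by $K$ together with their covariant derivatives of order at most $6$, and $\Om\wedge\bar\Om\ge K^{-1}\mathrm{vol}_g$. Its \emph{error} is
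\[
\|\Om\wedge\Om\|_{H^4}+\|\Om^-\|_{H^4}.
\]
\end{defn}

For $R>0$, let $RB$ be the nodal sphere obtained by multiplying all affine coordinates of $B$ by $R$. Let $(X_{R,c},\om_{R,c})$ be the manifold $(X_c,\om_c)$ built from $RB$.

\begin{prop}\label{prop:approx}
There are $K,\delta>0$ such that, for all large $R$ and all $c\in\R$, there is a $K$-bounded triple $(X_{R,c},g,\Om)$ with $\Im\Om=\om_{R,c}$ and error at most $e^{-\delta R}$.
\end{prop}

\begin{proof}
After an initial dilation, we may assume that the nodes of $B$ have disjoint standard neighbourhoods $\{|x|\le3\}$. Extend the metric $h$ from these to $B_0$. On $RB$ use the metric $R^2h$. By homogeneity it agrees with the metric $h$ of $\bB$ on the standard neighbourhoods $\{|x|\le3R\}$.

Let $\chi$ equal $1$ on $\{|x|\le1\}$ and $0$ outside $\{|x|\le2\}$, and put $\chi_R(x)=\chi(x/R)$. Define
\[
\Om=\Om_{\sfl}+d(\chi_R\alpha),\qquad g=g_{\sfl}+\chi_R\,(g_W-g_{\sfl}).
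\]
Over $\{|x|\le R\}$ these equal $\Om_W$ and $g_W$, so they extend across the nodal fibres. Since $\alpha$ is real, $\Im\Om=\om_{R,c}$.

Over $\{|x|\le1\}$ the geometry is that of a fixed compact subset of $W$. The rest of the base is covered by finitely many affine charts, independent of $R$ up to dilation: sectors around the nodes, and relatively compact charts of $B_0$. In the corresponding coordinates $(x,\theta)$, the form $\Om_{\sfl}$ is constant and the coefficients of $g_{\sfl}$ are $h_{kl}(x/R)$. These coefficients do not involve $c$. They are uniformly positive definite and have uniformly bounded derivatives, by homogeneity in the sectors and by compactness in the other charts. By Lemma \ref{lm:decay}, the triple is therefore $K$-bounded with $K$ independent of $R$ and $c$.

A $(2,0)$-form has square zero and is self-dual for any Hermitian metric. So $\Om\wedge\Om$ and $\Om^-$ are supported over the annuli $\{R\le|x|\le2R\}$. This region has volume $O(R^2)$. On it both tensors, with their derivatives, are exponentially small in $R$ by Lemma \ref{lm:decay}.
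\end{proof}

\section{The analytic step}\label{sec:analytic}

\subsection{Proof of Theorem \ref{thm:kahler}}\label{ss:proofkahler}
We deduce the theorem from the following statement. Its constant does not depend on the volume or the diameter.

\begin{prop}\label{prop:perturb}
For every $K$ there is $\epsilon_0>0$ with the following property. If $(X,g,\Om)$ is $K$-bounded with error at most $\epsilon_0$, then there is a smooth closed real $2$-form $\beta$ with $(\Om+\beta)^2=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:kahler} assuming Proposition \ref{prop:perturb}]
Let $(X,\om)\to B$ be an ATF. Choose $R$ so large that Proposition \ref{prop:approx} gives error at most $\epsilon_0$ for every $c$. The form $R\om$ defines an ATF over $RB$. By Proposition \ref{prop:twist}, $(X,R\om)$ is symplectomorphic to some $X_{R,c}$. So $X$ carries a closed form $\Om'=\Om+\beta$ with
\[
\Im\Om'=R\om,\qquad \Om'\wedge\Om'=0 .
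\]
These identities give $\Om'\wedge\bar\Om'=2R^2\om^2>0$. Hence the kernel of $\Om'$ in $TX\otimes\C$ is the $(0,1)$-bundle of an almost complex structure. It is integrable because $d\Om'=0$, and $\Om'$ is a holomorphic symplectic form for it.

Thus $X$ is a complex K3 surface. By Siu's theorem \cite{Si83} it is K\"ahler. By Yau's theorem \cite{Ya} it has a K\"ahler form $\om'$ with $2\om'^2=\Om'\wedge\bar\Om'$. Then $(\om',\Re\Om',\Im\Om')$ is a hyperk\"ahler triple. In particular $R\om=\Im\Om'$ is K\"ahler for one of the complex structures of this triple, and so is $\om$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:perturb}}
Constants $C$ below depend only on $K$. Summing local estimates over a uniformly locally finite cover by balls of fixed radius gives, for forms $\beta$ and $\beta'$,
\begin{gather}
\|\beta\|_{C^0}\le C\|\beta\|_{H^4},\qquad \|\beta\wedge\beta'\|_{H^4}\le C\|\beta\|_{H^4}\|\beta'\|_{H^4},\label{eq:sob}\\
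\|\beta\|_{H^4}\le C\big(\|d\beta\|_{H^3}+\|d{*}\beta\|_{H^3}+\|\beta\|_{L^2}\big).\label{eq:ell}
\end{gather}

\begin{lemma}\label{lm:inverse}
There is a linear map $P$ from real self-dual $2$-forms to real closed $2$-forms such that $(P\psi)^+=\psi$ and $\|P\psi\|_{H^4}\le C\|\psi\|_{H^4}$.
\end{lemma}

\begin{proof}
Hodge theory gives an orthogonal decomposition $\psi=\psi_0+d^+b$, where $\psi_0$ is harmonic and self-dual and $b$ is a coexact $1$-form. Put $P\psi=\psi_0+db$. Since $\int db\wedge db=0$, we have $\|db\|_{L^2}^2=2\|d^+b\|_{L^2}^2$. So $\|P\psi\|_{L^2}^2\le2\|\psi\|_{L^2}^2$. Also ${*}P\psi=2\psi-P\psi$, so $d{*}P\psi=2d\psi$. Now apply \eqref{eq:ell}.
\end{proof}

The lemma bounds $db$ but not $b$. This is why we need no estimate for the first eigenvalue of the Laplacian.

\begin{proof}[Proof of Proposition \ref{prop:perturb}]
By \eqref{eq:sob}, the form $(\Om^+)^2=\Om^2-(\Om^-)^2$ is pointwise $O(\epsilon_0)$. On the other hand,
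\[
\Om^+\wedge\bar\Om^+\ge\Om\wedge\bar\Om\ge K^{-1}\mathrm{vol}_g .
\]
So for small $\epsilon_0$, the real and imaginary parts of $\Om^+$ are nearly orthogonal and have nearly equal lengths, bounded away from zero. Hence the real bundle map
\[
\Lambda^+T^*X\to\Lambda^4T^*X\otimes\C,\qquad \psi\mapsto2\Om^+\wedge\psi,
\]
is surjective. It has a smooth right inverse $T$ with $\|T\|_{C^4}\le C$.

For $\beta=P\psi$ we have $\Om^+\wedge\beta=\Om^+\wedge\psi$. Therefore $(\Om+\beta)^2=0$ whenever $\psi$ is a fixed point of
\[
F(\psi)=-T\big(\Om^2+2\Om^-\wedge P\psi+P\psi\wedge P\psi\big).
\]
By \eqref{eq:sob} and Lemma \ref{lm:inverse}, we have in the $H^4$ norm
\begin{align*}
\|F(0)\|&\le C\epsilon_0,\\
\|F(\psi)-F(\psi')\|&\le C(\epsilon_0+\|\psi\|+\|\psi'\|)\,\|\psi-\psi'\|.
\end{align*}
For small $\epsilon_0$, the map $F$ is thus a contraction of the ball of radius $2C\epsilon_0$. Let $\psi$ be its fixed point.

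It remains to see that $\beta=\psi_0+db$ is smooth. The form $\psi_0$ is smooth, and $b\in H^5\subset C^{2,1/2}$ solves
\[
d^*b=0,\qquad d^+b+\psi_0+T\big(\Om^2+2\Om^-\wedge(\psi_0+db)+(\psi_0+db)^2\big)=0 .
\]
This is a first-order system with smooth coefficients. The symbol of its linearization at $b$ differs from that of $d^*\oplus d^+$ by $O(\epsilon_0)$, so it is elliptic. By elliptic regularity $b$ is smooth.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
We recall two consequences of the Torelli theorem.
\begin{itemize}
\item For any isometry $\varphi$ between the cohomology lattices of two K3 surfaces, one of $\pm\varphi$ is induced by a diffeomorphism \cite{Bo,Ma}.
\item Two cohomologous forms of K\"ahler type on a K3 surface are related by a diffeomorphism acting trivially on cohomology \cite[Proposition 2.1]{To}; see also \cite[\S1.4]{LN}.
\end{itemize}
The negative of a form of K\"ahler type is again of K\"ahler type. So these two facts give the following.

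\begin{lemma}\label{lm:torelli}
Let $(V,\om)$ and $(V',\om')$ be K3 surfaces with forms of K\"ahler type, and let $\varphi:H^2(V';\Z)\to H^2(V;\Z)$ be an isometry with $\varphi[\om']=[\om]$. Then there is a diffeomorphism $\Psi:V\to V'$ with $\Psi^*=\pm\varphi$ and $\Psi^*\om'=\pm\om$. \qed
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The conditions are necessary by Theorem \ref{thm:kahler} and Proposition \ref{prop:twist}.

Suppose they hold, and let $\mu:(X,\om_X)\to B$ be an ATF. In an even unimodular lattice, a primitive isotropic vector $f$ lies in a hyperbolic plane, whose orthogonal complement maps isometrically onto $f^\perp/\Z f$. So the isometry in (3) lifts to an isometry $\varphi:H^2(X;\Z)\to H^2(V;\Z)$ with $\varphi(f_B)=f$ and $[\om]-\varphi[\om_X]\in\R f$. After adding a form $\mu^*\tau$ to $\om_X$, we may assume $\varphi[\om_X]=[\om]$.

By Theorem \ref{thm:kahler}, $\om_X$ is of K\"ahler type. Let $\Psi:V\to X$ be given by Lemma \ref{lm:torelli}. Then $\mu\circ\Psi$ is an ATF over $B$ for one of the forms $\pm\om$. Changing the sign of the form only changes the signs of the flux coordinates, so $\mu\circ\Psi$ is an ATF over $B$ for $\om$.
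\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) follows from Theorem \ref{thm:kahler} and Lemma \ref{lm:torelli}.

In (2) the conditions are clearly necessary. Suppose they hold, and let $H$ be a hyperbolic plane with a primitive isotropic vector $f$. Then $f+\rho_B$ is a primitive vector of square $[\om]^2$ in the K3 lattice $H\oplus L_B$. All such vectors are equivalent under isometries \cite[Chapter I]{BHPV}, so Theorem \ref{thm:criterion} applies.

For (3) it remains to construct an ATF, given that $\om$ is of K\"ahler type and that $f$ is primitive with $f^2=f\cdot[\om]=0$. Let $\mathcal D$ be the $19$-dimensional complex manifold of K3 periods orthogonal to $f$. The periods
\[
[\om]+ib,\qquad b\cdot f=b\cdot[\om]=0,\quad b^2=[\om]^2,
\]
form a totally real submanifold $\mathcal S\subset\mathcal D$ of real dimension $19$. A very general point of $\mathcal S$ is the period of a marked K3 surface with Picard group $\Z f$. Such a surface is elliptic with fibre class $\pm f$, and the fibration persists for nearby periods in $\mathcal D$ \cite[Chapter VIII]{BHPV}.

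An elliptic K3 surface has small elliptic deformations with only $I_1$ singular fibres \cite{Mo}. So the nearby periods for which another singular fibre occurs form a proper analytic subset. This subset contains no open piece of $\mathcal S$. We obtain a marked elliptic K3 surface with only $I_1$ singular fibres, and a holomorphic $2$-form $\Om$ on it with $[\Re\Om]=[\om]$. Its elliptic fibration is an ATF for $\Re\Om$. By Theorem \ref{thm:criterion}, $(V,\om)$ has an ATF over the same base.
\end{proof}

\section{Almost toric fibrations from degenerations}\label{sec:deg}

In this section we prove Theorem \ref{thm:deg}. We first give a topological test for the period condition. We then construct the affine structure on $\Delta_\cX$ and apply the test to it. Recall that fluxes identify the integral tangent lattice of the base of an ATF with $H^1$ of the fibre.

\subsection{A topological test}

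\begin{prop}\label{prop:test}
Let $(X,\om_X)\to B$ be an ATF over a nodal sphere. Let $G\subset B$ be the complement of finitely many open discs whose closures are disjoint and contain no node. Let $Y\subset X$ be the preimage of $G\cap B_0$. Let $(V,\om)$ be a K3 surface with a form of K\"ahler type, and suppose that
\begin{enumerate}
\item there is a topological embedding $j:Y\to V$ with $j^*[\om]=[\om_X]|_Y$;
\item $[\om]^2=2\Area(B)$.
\end{enumerate}
Then $(V,\om)$ has an ATF over $B$.
\end{prop}

\begin{proof}
We identify $H_2$ and $H^2$ of closed manifolds by Poincar\'e duality. The set $Y$ is a deformation retract of $X\setminus\Sigma$, where $\Sigma$ is a finite nonempty union of fibres. Consider the exact sequence
\[
H_2(Y)\to H_2(X)\to H_2(X,X\setminus \Sigma)\cong H^2(\Sigma).
\]
Each fibre in $\Sigma$ contributes a copy of $\Z$ to $H^2(\Sigma)$, and the map to that copy is intersection with $f_B$. So $H_2(Y)$ maps onto $f_B^\perp$, and hence onto $L_B$.

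Choose a splitting $L_B\to H_2(Y)$ and compose it with $j_*$. Since $Y$ is connected, the resulting map $L_B\to H_2(V)$ preserves intersection numbers up to one overall sign. The sign is positive, because a lattice of signature $(18,2)$ does not embed in one of signature $(3,19)$. As $L_B$ is unimodular, we get $H^2(V;\Z)=H\oplus L_B$ with $H$ a hyperbolic plane.

By (1), $[\om]=u+\rho_B$ with $u\in H\otimes\R$. By (2), $u^2=0$. So $u$ is a real multiple of a primitive isotropic vector $f\in H$, and Theorem \ref{thm:criterion} applies to $f$.
\end{proof}

\subsection{The affine structure on the intersection complex}\label{ss:affine}
Fix an admissible degeneration with an almost toric datum. The affine length of an edge of $B_i$ is the value of $a$ on the corresponding double curve. So the $B_i$ glue along their edges to a model of $\Delta_\cX$.

\emph{Charts at the vertices.} Let $p$ be a vertex, and let $\sigma_p\subset M_p\otimes\R$ be the cone spanned by the regular characters. A corner of some $B_i$ at $p$ corresponds to a toric divisor of the local model, and so to a facet of $\sigma_p$. Let $M_{p,i}\subset M_p$ be the lattice of characters in the plane of this facet. These characters are invertible on $X_i\setminus D_i$ near the corner. Their winding numbers identify $M_{p,i}$ with $H^1$ of a nearby fibre of $\mu_i$, that is, with the integral tangent lattice of $B_i$. This takes the facet to the tangent cone of the corner, since both are cut out by nonnegativity on the two meridians of $D_i$.

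Thus a neighbourhood of $p$ in $\Delta_\cX$ is identified with a neighbourhood of $0$ in $\partial\sigma_p$. The vector $m_p$ is interior to $\sigma_p$, and $M_p=M_{p,i}\oplus\Z m_p$. So projection to $(M_p/\Z m_p)\otimes\R$ is a chart at $p$ that is compatible with the affine structures of the $2$-cells. This is the fan structure of \cite{GS}. For $\pi=z_1z_2z_3$ it is the canonical chart of \cite{CG}.

\emph{Coordinates along the edges.} Let $e$ be an edge from $p$ to $q$, between the cells $B_i$ and $B_j$. (These cells may coincide; the indices then refer to the two sides of $e$.) Let $C\cong\C^*$ be the double curve without its vertices, with a coordinate $z$ tending to $0$ at $p$. The curve $C$ is Stein and has trivial normal bundles. So there are holomorphic coordinates $(\xi,z)$ near $C$ in $X_i$ and $(\eta,z)$ near $C$ in $X_j$, in which $C$ is given by $\xi=0$ and by $\eta=0$.

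We write $[\,\cdot\,]$ for the class in $H^1$ of a nowhere zero function. A punctured tubular neighbourhood of $C$ in $X_i$ retracts onto a fibre of $\mu_i$. So $[\xi],[z]$ is an integral basis of tangent vectors to $B_i$ along $e$. The vector $[z]$ points along $e$ from $p$ to $q$, and $[\xi]$ points into $B_i$. The same holds for $[\eta],[z]$ and $B_j$. Hence there are integers $l_p$ and $l_q$ such that
\begin{equation}\label{eq:l}
[\xi]+[\eta]=l_p[z]\ \text{ in the chart at }p,\qquad [\xi]+[\eta]=l_q[z]\ \text{ in the chart at }q .
\end{equation}
We put $n_e=l_q-l_p$.

\begin{lemma}\label{lm:edge}
Let $A=\{r\le|z|\le r'\}\subset C$, with $r$ small and $r'$ large, both generic. The functions $\xi,\eta,z$ extend to a neighbourhood of $A$ in $\cX$ so that, together with $t=\pi$, they identify it with a neighbourhood of $A$ in a hypersurface
\[
\xi\eta=t^k g(z,t),\qquad k\ge1 .
\]
The function $g(\cdot,0)$ is nonzero on $\partial A$. It has winding number $l_p$ on $|z|=r$ and $l_q$ on $|z|=r'$. For small $t\neq0$, the function $g(\cdot,t)$ has exactly $n_e$ zeros in $A$, all simple.
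\end{lemma}

\begin{proof}
Extend $\xi$ and $\eta$ by zero to the other branch. Then $\xi,\eta,z$ are holomorphic on $\cX_0$ near $C$ and embed it as $\{\xi\eta=0\}$. A Stein subvariety of a complex space has a basis of Stein neighbourhoods \cite{Si76}. So these functions extend to $\cX$ near $C$, and $(\xi,\eta,z,t)$ is an embedding near $A$.

Since $\cX_0$ is reduced, $\xi\eta=tH$ on $\cX$ for a holomorphic function $H$, which we extend to a neighbourhood of $A$ in $\C^4$. The hypersurface $\xi\eta=tH$ contains $\cX$ and has the same central fibre. By flatness of $\pi$ and Nakayama's lemma, it equals $\cX$ near $A$.

We now apply the Morse lemma with parameters $(z,t)$. For small $t$, the function $\xi\eta-tH$ has a unique critical point near $\xi=\eta=0$. Translate it to the origin. The function becomes ${}^t\nu\, Q\,\nu-E(z,t)$, where $\nu=(\xi,\eta)$ and $Q(\nu,z,t)$ is a symmetric matrix equal to a constant $Q_0$ at $t=0$. Replacing $\nu$ by $(Q_0^{-1}Q)^{1/2}\nu$ brings the equation to the form $\xi\eta=E(z,t)$. These changes are defined along all of $A$ and are trivial at $t=0$.

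We have $E(z,0)=0$. Since $\cX_t$ is smooth for $t\ne0$, the zeros of $E(\cdot,t)$ are simple. So $E=t^kg$ with $k\geq 1$ and $g(\cdot,0)\not\equiv0$. For generic $r$ and $r'$, the function $g(\cdot,0)$ has no zero on $\partial A$.

For small $\epsilon$, and then small $t\ne0$, the set
\[
T_t=\cX_t\cap\{|z|=r,\ |\xi|\le\epsilon,\ |\eta|\le\epsilon\}
\]
is the product of a $2$-torus and an interval. It lies in the open orbit of the toric model at $p$. Winding numbers give a homomorphism $M_p\to H^1(T_t;\Z)$, which kills $m_p$. As $t\to0$, the end $|\xi|=\epsilon$ of $T_t$ converges to a torus in $X_i\setminus D_i$. So the elements $[\xi],[z]$ of $M_{p,i}$ map to the classes of the functions $\xi,z$ on $T_t$. The same holds for $[\eta]$, using the other end. By \eqref{eq:l} we get $[g]=[\xi]+[\eta]=l_p[z]$ in $H^1(T_t)$.

The argument at $q$ is the same. The last claim follows from the argument principle.
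\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:affine}]
By Lemma \ref{lm:edge}, $n_e\ge0$. The chosen points cut $e$ into intervals, which we number $0,\dots,n_e$ starting from $p$. Across interval number $d$ we join the affine structures of $B_i$ and $B_j$ by the rule
\begin{equation}\label{eq:rule}
[\xi]+[\eta]=(l_p+d)[z].
\end{equation}
This rule does not depend on the choice of $\xi$ and $\eta$, and by \eqref{eq:l} it agrees with the charts at $p$ and $q$. Near a chosen point the result is the nodal plane, with $[z]=\partial_{x_2}$ and $B_i=\{x_1\ge0\}$.

If $\cX$ is smooth, then $k=1$ and $g(\cdot,0)$ has no zeros, so $n_e=0$. The structure of \cite{CG} and the Gross--Siebert structure are determined by their $2$-cells and their vertex charts, which agree with ours.
\end{proof}

\subsection{Proof of Theorem \ref{thm:deg}}
Let $(X,\om_X)\to B=\Delta_\cX$ be an ATF. We verify the hypotheses of Proposition \ref{prop:test}. They involve only the manifold $\cX_t$ and the class $a|_{\cX_t}$, so by Ehresmann's theorem we may take $t$ as small as we like. Hypothesis (2) holds because $\cX_t$ is homologous to $\sum X_i$ in $\cX$:
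\[
[\om]^2=\sum_i\int_{X_i}\om_i^2=2\sum_i\Area(B_i).
\]
We establish (1) in four steps.

\medskip\noindent\emph{Step 1: The region $G$.}
For each edge $e$, fix an annulus $A$ as in Lemma \ref{lm:edge}. Fix also a compact interval $I_e$ in the interior of $e$, whose interior contains the nodes of $e$.

Near $C$ the fibration $\mu_i$ is toric. So there are smooth coordinates $(\tilde\xi,\tilde z)$ on a tubular neighbourhood of $C$ in $X_i$, in which its fibres are the level sets of $(|\tilde\xi|,|\tilde z|)$. We may take them compatible with the complex orientations, with $|\tilde z|$ increasing from $p$ to $q$, and with the annulus $r\le|\tilde z|\le r'$ in $C$ lying over $I_e$. The annuli parametrized by $z$ and $\tilde z$ are isotopic in $C$. By isotopy extension and uniqueness of tubular neighbourhoods, an isotopy of $(X_i,D_i)$, supported near a compact subset of $C$, arranges that $\tilde z=z$ and $|\tilde\xi|=|\xi|$ near $A$.

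Pulling back $(\om_i,\mu_i)$ by this isotopy changes neither $[\om_i]$ nor the nodal sphere $B$. Doing this on both sides of every edge, we may assume that $\mu_i(A)=\mu_j(A)=I_e$. We may also assume that, near $A$, the fibres of $\mu_i$ and $\mu_j$ are the level sets of $(|\xi|,|z|)$ and $(|\eta|,|z|)$.

For small $\epsilon>0$ put
\[
R_{e,i}=\mu_i\{|\xi|\le\epsilon,\ z\in A\},\qquad \ell_{e,i}=\mu_i\{|\xi|=\epsilon,\ z\in A\},
\]
and define $R_{e,j}$ and $\ell_{e,j}$ in the same way. Then $R_e=R_{e,i}\cup R_{e,j}$ is a topological rectangle with opposite sides $\ell_{e,i}$ and $\ell_{e,j}$. Choose a closed disc $B_i'$ in the interior of $B_i$, which contains the nodes of $\mu_i$ in its interior and meets each $R_{e,i}$ exactly in $\ell_{e,i}$. The complement of
\[
G=\bigcup_iB_i'\cup\bigcup_eR_e
\]
is a union of discs around the vertices, as required in Proposition \ref{prop:test}. Let $Y_i$ and $Y_e$ be the parts of $Y$ over $B_i'$ and $R_e$.

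\medskip\noindent\emph{Step 2: A torus fibration over $G$ inside $\cX_t$.}
Near the compact set $\mu_i^{-1}(B_i')$ the map $\pi$ is a submersion. Choose a smooth trivialization of $\pi$ there which, near $\mu_i^{-1}(\ell_{e,i})$, keeps $\xi$ and $z$ constant. For small $t$ it gives an embedding $\iota_i:\mu_i^{-1}(B_i')\to\cX_t$. Put
\[
V_e=\cX_t\cap\{|\xi|\le\epsilon,\ |\eta|\le\epsilon,\ z\in A\}.
\]
For small $t$, the set $V_e$ meets the images of $\iota_i$ and $\iota_j$ exactly in its ends $|\xi|=\epsilon$ and $|\eta|=\epsilon$. There are no other intersections between these pieces.

The circle acts on $V_e$ by $(e^{i\vartheta}\xi,e^{-i\vartheta}\eta,z)$. The functions $z$ and
\[
y=\frac{\epsilon\,(|\xi|-|\eta|)}{\epsilon^2-|\xi\eta|}
\]
identify the orbit space with $A\times[-1,1]$, the two ends being $y=\pm1$. The action is free except over the $n_e$ points where $y=0$ and $g(z,t)=0$. Choose a homeomorphism $\Theta$ of $A\times[-1,1]$ that preserves $y$, is the identity near the boundary, and moves these points to points with distinct values of $|z|$. Then
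\[
(|z|,y)\circ\Theta:\ V_e\to[r,r']\times[-1,1]
\]
is a torus bundle away from $n_e$ points of the segment $y=0$. Identify the target with $R_e$, so that this segment goes to $I_e$, these points go to the nodes, and on the two ends the map agrees with $\mu_i\circ\iota_i^{-1}$ and $\mu_j\circ\iota_j^{-1}$.

A basis for $H^1$ of the fibre is given by $[\xi],[z]$ where $y>0$, and by $[\eta],[z]$ where $y<0$. A fibre over interval number $d$ of $e$ projects to a circle in $A$. This circle and the circle $|z|=r$ bound a region containing $d$ zeros of $g(\cdot,t)$. On such a fibre we therefore have
\[
[\xi]+[\eta]=[g]=(l_p+d)[z],
\]
which is the rule \eqref{eq:rule}. We have thus obtained a torus bundle over $G\cap B_0$ inside $\cX_t$, whose local system $H^1$ is the integral tangent lattice of $B$.

\medskip\noindent\emph{Step 3: The embedding.}
By \cite{Du}, there is a fibred symplectomorphism from $Y_i$ to $\mu_i^{-1}(B_i'\cap B_0)$. We use it to regard $Y_i$ as a subset of $X_i$, and we put $j=\iota_i$ on $Y_i$.

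Over $R_e\cap B_0$, consider the bundle of homeomorphisms from the fibres of $Y_e$ to those of $V_e$ that induce the given identification of $H^1$. Its fibres are path connected, because homotopic homeomorphisms of a torus are isotopic. We already have a section over $\ell_{e,i}\cup\ell_{e,j}$, and $R_e\cap B_0$ deformation retracts onto a graph containing these two arcs. So the section extends. This defines $j$ on $Y_e$ and gives an embedding $j:Y\to\cX_t$.

\medskip\noindent\emph{Step 4: The periods.}
The closed disc $\{p\}\cup\{|z|\le r'\}$ in the double curve is contractible. So it has a neighbourhood $N_e\subset\cX$ on which $a$ vanishes. Let $Q_{e,i}\subset X_i$ be the preimage of a thin convex subset of $B_i$ that runs along $e$ and contains $p$ and $R_{e,i}$. Then $Q_{e,i}$ is contractible. We take $\epsilon$ and $t$ so small that $N_e$ contains the images of $Q_{e,i}$ and $Q_{e,j}$, as well as the set $\{|\xi|,|\eta|\le\epsilon,\ z\in A,\ |\pi|\le|t|\}$.

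Let $\lambda_{e,i}$ be a primitive of $\om_i$ on $Q_{e,i}$. Its integral over a loop in a fibre is the flux coordinate of that loop, normalized to vanish at $p$. On $R_e\cap B_0$ we use affine charts with origin at $p$, continued along $e$. Their transition maps are linear, since they fix the line of $e$ pointwise. So in action-angle coordinates based on a Lagrangian section, $\lambda_e=x_1d\theta_2-x_2d\theta_1$ is a global primitive of $\om_X$ on $Y_e$, with the same normalization. The set $Y_e\cap Y_i$ is the product of a fibre and an arc. Hence
\begin{equation}\label{eq:exact}
\lambda_e-\lambda_{e,i}\quad\text{is exact on }Y_e\cap Y_i .
\end{equation}

Any class in $H_2(Y)$ is represented by a cycle $\Gamma=\sum\Gamma_i+\sum\Gamma_e$, where $\Gamma_i$ is a smooth chain in $Y_i$ and $\Gamma_e$ is a smooth chain in $Y_e$. We have $\partial\Gamma_e=\gamma_{e,i}+\gamma_{e,j}$, for $1$-cycles $\gamma_{e,i}$ in $Y_e\cap Y_i$ and $\gamma_{e,j}$ in $Y_e\cap Y_j$. Choose chains $\Gamma_{e,i}$ in $Q_{e,i}$ with boundary $\gamma_{e,i}$, and likewise for $j$. By \eqref{eq:exact} and Stokes' theorem,
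\[
\int_{\Gamma_e}\om_X=\int_{\Gamma_{e,i}}\om_i+\int_{\Gamma_{e,j}}\om_j .
\]
Each $\widehat\Gamma_i=\Gamma_i+\sum_e\Gamma_{e,i}$ is a cycle in $X_i$. Therefore
\[
\int_\Gamma\om_X=\sum_i\int_{\widehat\Gamma_i}\om_i=\Big\langle a,\sum_i\widehat\Gamma_i\Big\rangle .
\]
Now move each $\iota_i(\Gamma_i)$ back to $\Gamma_i$ through the trivialization of Step 2. During this homotopy $\gamma_{e,i}$ stays in $N_e$. So $j_*\Gamma-\sum\widehat\Gamma_i$ is homologous in $\cX$ to a sum of cycles, each of which lies in one $N_e$. The class $a$ vanishes on these cycles. Hence
\[
\int_\Gamma\om_X=\langle a,j_*\Gamma\rangle=\langle[\om],j_*\Gamma\rangle .
\]
This is hypothesis (1) of Proposition \ref{prop:test}, and the theorem follows. \qed

\subsection{Proof of Corollary \ref{cor:toric}}
Let $s_0$ be the section of $-K_Z$ that vanishes on the toric boundary. A nef line bundle on $Z$ is globally generated. So a general section $s_1$ is nonzero at all torus-fixed points. Its zero set is smooth, because smoothness is an open condition and $V$ is smooth. Put
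\[
\cX=\{s_0+ts_1=0\}\subset Z\times D .
\]
For a small disc $D$, the fibres $\cX_t$ with $t\neq0$ are smooth K3 surfaces, and $\cX_0$ is the toric boundary.

Since $Z$ is Gorenstein, it is smooth or has a transverse singularity of type $A$ along each one-dimensional orbit. So $\cX_0$ has normal crossings there. Near a fixed point, $\cX$ is the graph of $-s_0/s_1$. This function is a unit times a character vanishing to order one on each toric divisor. Hence $\cX$ is admissible.

The pullback of $a$ and the moment maps of the toric divisors form an almost toric datum. By Lemma \ref{lm:affine}, the nodal sphere $\Delta_\cX$ is $\partial P$ with the stated structure. The smooth members of $|-K_Z|$ form a connected family, so there is a diffeomorphism $\cX_t\to V$ preserving the restriction of $a$. Apply Theorem \ref{thm:deg} to the pullback of $\om$. \qed

\begin{thebibliography}{BHPV}

\bibitem[AET]{AET} V. Alexeev, P. Engel and A. Thompson, \emph{Stable pair compactification of moduli of K3 surfaces of degree 2}, arXiv:1903.09742.

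\bibitem[Au]{Au} D. Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[Bo]{Bo} C. Borcea, \emph{Diffeomorphisms of a K3 surface}, Math. Ann. 275 (1986).

\bibitem[CBM]{CBM} R. Casta\~no-Bernard and D. Matessi, \emph{Lagrangian 3-torus fibrations}, J. Differential Geom. 81 (2009).

\bibitem[CG]{CG} P. Chakravarthy and Y. Groman, \emph{Almost toric fibrations on K3 surfaces via degenerations}, arXiv:2502.04304.

\bibitem[Do]{Do} S. K. Donaldson, \emph{Two-forms on four-manifolds and elliptic equations}, in: Inspired by S. S. Chern, World Scientific, 2006.

\bibitem[Du]{Du} J. J. Duistermaat, \emph{On global action-angle coordinates}, Comm. Pure Appl. Math. 33 (1980).

\bibitem[Ev]{Ev} J. D. Evans, \emph{Lectures on Lagrangian torus fibrations}, Cambridge University Press, 2023; arXiv:2110.08643.

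\bibitem[Fo]{Fo} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. 112 (2019).

\bibitem[Fu]{Fu} K. Fukaya, \emph{Multivalued Morse theory, asymptotic analysis and mirror symmetry}, Proc. Sympos. Pure Math. 73, Amer. Math. Soc., 2005.

\bibitem[Gr]{Gr} M. Gross, \emph{Examples of special Lagrangian fibrations}, in: Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific, 2001.

\bibitem[GS]{GS} M. Gross and B. Siebert, \emph{Mirror symmetry via logarithmic degeneration data I}, J. Differential Geom. 72 (2006).

\bibitem[GW]{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000).

\bibitem[HK]{HK} P. Hacking and A. Keating, \emph{Homological mirror symmetry for projective K3 surfaces}, arXiv:2503.05680.

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Affine structures and non-archimedean analytic spaces}, in: The unity of mathematics, Birkh\"auser, 2006.

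\bibitem[LS]{LS} N. C. Leung and M. Symington, \emph{Almost toric symplectic four-manifolds}, J. Symplectic Geom. 8 (2010).

\bibitem[LN]{LN} T.-J. Li and S. Ning, \emph{The spaces of K\"ahler and holomorphically tamed symplectic forms on closed 4-manifolds}, arXiv:2607.18778.

\bibitem[Ma]{Ma} T. Matumoto, \emph{On diffeomorphisms of a K3 surface}, in: Algebraic and topological theories, Kinokuniya, 1986.

\bibitem[Mo]{Mo} B. Moishezon, \emph{Complex surfaces and connected sums of complex projective planes}, Lecture Notes in Math. 603, Springer, 1977.

\bibitem[OAI]{OAI} OpenAI, \emph{Deforming hypersymplectic four-manifolds to hyperk\"ahler triples}, preprint, September 2026, github.com/openai/math.

\bibitem[Sa]{Sa} D. Salamon, \emph{Uniqueness of symplectic structures}, Acta Math. Vietnam. 38 (2013).

\bibitem[Si76]{Si76} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. 38 (1976).

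\bibitem[Si83]{Si83} Y.-T. Siu, \emph{Every K3 surface is K\"ahler}, Invent. Math. 73 (1983).

\bibitem[Sy]{Sy} M. Symington, \emph{Four dimensions from two in symplectic topology}, Proc. Sympos. Pure Math. 71, Amer. Math. Soc., 2003.

\bibitem[To]{To} S. Tolman, \emph{Non-Hamiltonian actions with isolated fixed points}, Invent. Math. 210 (2017).

\bibitem[VW]{VW} S. V\~u Ng\d{o}c and C. Wacheux, \emph{Smooth normal forms for integrable Hamiltonian systems near a focus-focus singularity}, Acta Math. Vietnam. 38 (2013).

\bibitem[Ya]{Ya} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem[Zu]{Zu} N. T. Zung, \emph{Symplectic topology of integrable Hamiltonian systems, II: Topological classification}, Compositio Math. 138 (2003).

\end{thebibliography}

\end{document}
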